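# Surface-order asymptotics in the parabolic Anderson model with Poissonian obstacles

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the equation $\partial_tu=\Delta u-Vu$ on $\mathbb R^d$, $d\ge2$, where $V$ consists of radially symmetric soft or hard obstacles placed at the points of a Poisson process. By the Donsker–Varadhan theorem, the logarithm of the expected total mass is governed, to leading order, by the cost of emptying a ball of radius $R\asymp t^{1/(d+2)}$ and staying in it. We prove that the next term is a constant $\sigma$ times the surface area of this ball, with an error smaller by a power of $R$. For hard obstacles this gives the second term in the asymptotics of the Wiener sausage. The same constant gives the second term of the Lifshitz tail and of the almost-sure asymptotics. The proof extracts a piece of the boundary layer of the optimal island and uses reflected copies of it to build an island of a different size.

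## 1. Introduction

Heat flow in a random medium is intermittent: at large times it is carried by rare, unusually favourable regions called islands. A quantitative theory has to know how good these islands are and what they cost. For potentials with doubly-exponential tails the islands are bounded, and their eigenvalues were found to second order in [GM98]. This underlies the theory of mass concentration and aging in [BKS18]. For potentials bounded from above the islands grow, and their cost has been identified only to first order. Here we find the second order in the classical example of this class.

Let $\Pi$ be a Poisson point process of intensity $\nu>0$ in $\mathbb R^d$, and let $W\ge0$ be the shape of an obstacle. The *parabolic Anderson model* is the Cauchy problem
$$\partial_tu=\Delta u-Vu,\qquad u(\cdot,0)=\delta_0,\qquad V(x):=\sum_{y\in\Pi}W(x-y).\tag{1.1}$$
If $X$ is Brownian motion with generator $\Delta$, the total mass of the solution is
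$$U(t):=\int u(x,t)\,dx=\mathbb E_0\exp\Big\{-\int_0^tV(X_s)\,ds\Big\}.\tag{1.2}$$
We write $\langle\cdot\rangle$ for expectation over $\Pi$. When $W=\infty$ on a ball of radius $a$ and $W=0$ elsewhere,
$$\langle U(t)\rangle=\mathbb E_0\,e^{-\nu|\mathcal S^a_t|},\tag{1.3}$$
where the *Wiener sausage* $\mathcal S^a_t$ is the $a$-neighbourhood of $X[0,t]$.

The problem also has a spectral side. For $G\subset\mathbb R^d$ put
$$\mathcal H_G(f):=\int_G\big(|\nabla f|^2+Vf^2\big),\qquad \mathcal H:=\mathcal H_{\mathbb R^d},$$
with $\infty\cdot0=0$. For open $G$, the principal Dirichlet eigenvalue of $-\Delta+V$ is
$$\lambda_G:=\inf\{\mathcal H(f):f\in H^1_0(G),\ \|f\|_2=1\}.$$
Let $B_\rho$ be the centred ball of radius $\rho$, let $\omega_d=|B_1|$, and let $\lambda_*$ be the principal Dirichlet eigenvalue of $-\Delta$ in $B_1$. Emptying $B_\rho$ costs about $e^{-\nu|B_\rho|}$, and staying there costs about $e^{-t\lambda_*/\rho^2}$. The best compromise is
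$$\Phi(t):=\min_{\rho>0}\Big\{\nu|B_\rho|+\frac{t\lambda_*}{\rho^2}\Big\}=\frac{d+2}{2}\,\nu\omega_dR^d,\qquad R:=\Big(\frac{2\lambda_*t}{d\nu\omega_d}\Big)^{1/(d+2)}.\tag{1.4}$$
Donsker and Varadhan [DV75] proved that $\ln\langle U(t)\rangle\sim-\Phi(t)$.

This leading term does not depend on $W$. The obstacles are felt only near the boundary of the ball, and a correction of order $R^{d-1}$ has long been expected. We prove that the boundary has a well-defined free energy per unit area, and that this one constant controls the annealed, spectral and almost-sure asymptotics.

## 2. Main results

Throughout, $t$ and $R$ are related by (1.4), and
$$S:=|\partial B_R|=d\omega_dR^{d-1},\qquad\Lambda_t:=(-t,t)^d.$$
Constants $c,C\in(0,\infty)$ depend only on $d,\nu,W$ and may change from line to line.

### 2.1 Assumptions

**Assumption 2.1.** *We have $d\ge2$. The function $W$ is radially symmetric and vanishes outside $\overline B_a$ for some $a>0$. Either $W$ is bounded, measurable and bounded away from zero near the origin (soft obstacles), or $W=\infty$ on $\overline B_a$ (hard obstacles).*

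This assumption is in force everywhere below.

### 2.2 Results: Annealed asymptotics

**Theorem 2.2 (Surface-order term).** *There are $\sigma=\sigma(d,\nu,W)\in\mathbb R$ and $\delta=\delta(d)\in(0,\frac1{20})$ such that, as $t\to\infty$,*
$$\ln\langle U(t)\rangle=-\Phi(t)-\sigma S+O(R^{d-1-\delta}).\tag{2.1}$$

In particular, for the Wiener sausage,
$$\ln\mathbb E_0\,e^{-\nu|\mathcal S_t^a|}=-c_1t^{\frac d{d+2}}-c_2t^{\frac{d-1}{d+2}}+O\big(t^{\frac{d-1-\delta}{d+2}}\big),$$
where $c_1$ is the Donsker–Varadhan constant and $c_2$ is an explicit multiple of $\sigma$.

### 2.3 Results: Lifshitz tail

Let $N$ be the right-continuous integrated density of states of $-\Delta+V$.

**Theorem 2.3 (Second-order Lifshitz tail).** *As $E\downarrow0$, with $r:=\sqrt{\lambda_*/E}$,*
$$\ln N(E)=-\nu|B_r|-\sigma|\partial B_r|+O(r^{d-1-\delta}).\tag{2.2}$$

### 2.4 Results: Almost-sure asymptotics

Define $\varrho_t$ by $\nu|B_{\varrho_t}|=d\ln t$. To leading order, this is the radius of the largest empty ball in $\Lambda_t$.

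**Theorem 2.4 (Effective radius of the best island).** *Almost surely, as $t\to\infty$,*
$$\lambda_{\Lambda_t}=\lambda_*\Big(\varrho_t-\frac\sigma\nu+O(\varrho_t^{-\delta/2})\Big)^{-2}.\tag{2.3}$$
*For soft obstacles, (2.3) also holds with $-\frac1t\ln U(t)$ on the left.*

Thus the effective radius of the best island, which diverges, is determined up to an error that tends to zero.

### 2.5 Results: The surface tension

We call $\sigma$ the *surface tension*. It is given by a variational formula over finite pieces of boundary layer, the *tiles* of Section 4.1. It takes both signs.

**Theorem 2.5.**

1. *The constant $\sigma$ is the infimum of the costs of all tiles, and $\sigma\le\nu a$.*
2. *For soft obstacles with $\nu a^2\|W\|_1<3/8$, we have $\sigma<0$.*
3. *For hard obstacles, $\sigma-\nu a$ is non-decreasing in $a$. In particular, $\sigma>0$ for all large $a$.*

Section 3 discusses earlier work and the idea of the proof. Section 4 derives the theorems from two propositions. After the preparations of Section 5, the first is proved in Section 6 and the second in Sections 7–8.

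## 3. Connections and heuristics

### 3.1 Relations to earlier work

The leading term in (2.2) was predicted by Lifshitz [L65] and derived from [DV75] by Nakao [N77]; see also [PF92]. The leading term of the almost-sure asymptotics is due to Sznitman [S98]. Lattice potentials bounded from above were treated to first order in [BK01].

Corrections were studied non-rigorously in [FL75] and [L84]. The second paper predicts a term of surface order for the random walk among traps; see also the discussion in [DFSX20]. On the rigorous side, the method of enlargement of obstacles [S98, Section 4.5] gives
$$-CR^{d-1}\le\ln\langle U(t)\rangle+\Phi(t)\le R^{d-\kappa}$$
for some $\kappa\in(0,1)$. To our knowledge, the existence of a second-order coefficient has not been established for any $d\ge2$.

Much more is known about the geometry of the island. Confinement of the path to a ball was proved in [B94], [S98] and [P99]. On the lattice, [DFSX20] shows that the range fills a ball and has a boundary of surface order up to logarithms, and [DX20] proves quenched localization in a single ball.

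Several ideas below come from elsewhere. Stability in the Faber–Krahn inequality is a standard tool in the works just cited; we use the form in [BDV15]. Completing the square as in (3.1) is the Modica–Mortola device [M87], applied to the functional of Alt and Caffarelli [AC81]. Our coarse graining follows the spirit of [S98] and of the Wulff construction [C06]. The use of mirror images recalls chessboard estimates [FILS78].

The reflections use the isotropy of the model. We do not treat non-radial obstacles or lattice models, where the surface tension should depend on the direction.

### 3.2 Some heuristics

Normalize the principal eigenfunction $\psi$ of the island so that $\|\psi\|_2^2=t$. Its energy is then $t\lambda$, the exponent in the Feynman–Kac weight. For the optimal ball, $\psi$ has boundary slope
$$q:=\sqrt\nu.$$
So $\psi$ is of order one in a layer of unit thickness. In this layer, moving one obstacle changes the weight by a factor of order one. The layer is therefore random, and it should have a free energy proportional to its area.

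There are two difficulties. First, stability estimates locate the layer only up to a power of $R$, while moving it by a unit distance changes both terms in (1.4) at order $R^{d-1}$. We use the identity
$$|\nabla\psi|^2+\nu=|\nabla\psi-qe|^2+2q\,e\cdot\nabla\psi,\qquad|e|=1.\tag{3.1}$$
Across the layer, the last term integrates to a quantity that does not depend on where the layer is.

Second, distant parts of the layer interact through $\psi$. However, $\psi$ is analytic in the vacant region, so its values there can be recorded with entropy $o(R^{d-1})$. Once they are recorded, the layer splits into independent pieces with deterministic boundary values. One piece is at least as good as the average, and its mirror images fit together. They can be used to cover the boundary of a ball of a very different radius, which shows that the free energy per unit area hardly depends on $R$.

## 4. Main results from key propositions

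Put $\mu:=\lambda_*/R^2$. Let $\varphi_R\ge0$ be the principal Dirichlet eigenfunction of $-\Delta$ in $B_R$, extended by zero and normalized by $\|\varphi_R\|_2^2=t$. Rellich's identity gives $R\int_{\partial B_R}|\nabla\varphi_R|^2=2\mu t$, and (1.4) gives $2\mu t=\nu RS$. Hence
$$|\nabla\varphi_R|=q\ \text{ on }\partial B_R,\qquad\mu\int\varphi_R=qS,\qquad\Phi(t)=\nu|B_R|+\mu t,\qquad\Phi'(t)=\mu.\tag{4.1}$$
Define $Z(t)$ and $\sigma_R$ by
$$Z(t):=\big\langle e^{-t\lambda_{\Lambda_t}}\big\rangle=e^{-\Phi(t)-\sigma_RS}.$$
Emptying $B_{R+a}$ shows that
$$\sigma_R\le\nu a+O(1/R).\tag{4.2}$$

### 4.1 Tiles

A *tile* consists of the following deterministic data:

- a box $\mathcal C=(0,L)^{d-1}\times(-h,0)$ with $L\ge1$ and $h>a+1$;
- a Borel set $A\subset\mathcal C$ that contains $\mathcal C\cap\{x_d>-a\}$;
- a function $g$ on $\partial\mathcal C$ that equals a constant $\kappa>0$ on the top face $\{x_d=0\}$;
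- a number $\mathcal E\ge0$.

Call $f\in H^1(\mathcal C)$ *admissible* if it has trace $g$, vanishes within distance $a+1$ of the bottom face, and vanishes at all points within distance $a$ of both $\partial\mathcal C$ and $\mathcal C\setminus A$.

Let $V'$ be the potential generated by the points of $\Pi$ in $\mathcal C\setminus A$ only. Let $p$ be the probability that some admissible $f$ satisfies
$$\int_{\mathcal C}\big(|\nabla f|^2+V'f^2\big)\le\mathcal E.\tag{4.3}$$
The minimal energy is lower semicontinuous in the positions of the points, so this event is measurable. We require $p>0$, and set
$$\alpha:=\frac{\nu|A|-\ln p}{L^{d-1}},\qquad\beta:=\frac{\mathcal E}{L^{d-1}}-2q\kappa.$$
The *cost* of the tile is $\alpha+\beta$. Its *size* is $\max\{L,h,\kappa,\mathcal E,-\ln p\}$.

### 4.2 Gluing and extraction

The first proposition builds an island from any tile that is not too large.

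**Proposition 4.1 (Gluing).** *For all large $R$ and every tile of size at most $R^{1/100}$,*
$$\operatorname{Prob}\Big(t\lambda_{B_{2R}}\le\mu t+(\beta+R^{-1/5})S\Big)\ge\exp\big\{-\nu|B_R|-(\alpha+R^{-1/5})S\big\}.$$
*Consequently, $\sigma_R\le\alpha+\beta+2R^{-1/5}$.*

The second finds a good tile in the optimal island.

**Proposition 4.2 (Extraction).** *There is $\delta=\delta(d)\in(0,\frac1{20})$ such that, for all large $R$, some tile has size at most $R^{1/200}$ and cost at most $\sigma_R+R^{-\delta}$.*

### 4.3 Proof of the annealed asymptotics

We use two standard properties of the integrated density of states [PF92, S98]:
$$\int e^{-tE}N(dE)=\langle u(0,t)\rangle,\qquad \operatorname{Prob}(\lambda_G\le E)\le|G|\,N(E)\ \text{ for every cube }G.\tag{4.4}$$

**Lemma 4.3.** *For large $t$, we have $t^{-C}Z(t)\le\langle U(t)\rangle\le t^CZ(t)$ and $\langle u(0,t)\rangle\le t^CZ(t)$.*

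*Proof.* Let $\mathsf p_1$ be the free heat kernel at time one, let $\lambda=\lambda_{\Lambda_t}$, and let $s\in[t-1,t]$. Paths that leave $\Lambda_t$ contribute at most $e^{-ct}$ to $U(s)$. The others contribute at most $\|\mathsf p_1\|_2|\Lambda_t|^{1/2}e^{-(s-1)\lambda}$. Treating $\lambda\le1$ and $\lambda>1$ separately, we get
$$U(s)\le Ct^{d/2}e^{-t\lambda}+e^{-ct}.\tag{4.5}$$
By (4.2), $e^{-ct}=o(Z(t))$. Since $u(0,t)\le CU(t-1)$, both upper bounds follow.

Let $U_x$ be the total mass for the starting point $x$. If $\lambda_G\le1$, the $L^2$-normalized ground state $\varphi$ in $G$ satisfies $\|\varphi\|_\infty\le e\|\mathsf p_1\|_2$, and so $\|\varphi\|_1\ge c$. The spectral expansion then gives
$$\int_GU_x(s)\,dx\ge c\,e^{-s\lambda_G}.\tag{4.6}$$
For the lower bound, take $G=\Lambda_t$ and $s=t$, average, and use stationarity. The event $\lambda>1$ contributes at most $e^{-t}$ to $Z(t)$. ∎

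*Proof of Theorem 2.2.* Let $R$ be large and $R'\ge R^{1/2}$. The tile that Proposition 4.2 provides at radius $R$ is small enough for Proposition 4.1 at radius $R'$. Hence
$$\sigma_{R'}\le\sigma_R+3R^{-\delta}.$$
If $R\le R'\le R^2$, this also applies with the roles exchanged, so $|\sigma_{R'}-\sigma_R|\le3R^{-\delta}$. Summing along $R,R^2,R^4,\dots$ shows that $\sigma_R$ has a finite limit $\sigma$, and that
$$\sigma_R=\sigma+O(R^{-\delta}).\tag{4.7}$$
Lemma 4.3 now gives (2.1), because $\ln t=o(R^{d-1-\delta})$. ∎

### 4.4 Proof of the Lifshitz tail and the almost-sure asymptotics

Write $\Psi(r):=\nu|B_r|+\sigma|\partial B_r|$.

*Proof of Theorem 2.3.* Choose $t$ so that $R=r$, that is, $\mu=E$. By (4.4), Lemma 4.3 and (4.7),
$$N(E)\le e^{\mu t}t^CZ(t)\le\exp\{-\Psi(r)+Cr^{d-1-\delta}\}.$$

For the lower bound, take the tile of Proposition 4.2 at radius $r$. It has $|\alpha|,|\beta|\le Cr^{1/200}$ and $\alpha+\beta\le\sigma+Cr^{-\delta}$. Apply Proposition 4.1 at the radius
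$$\rho:=r+(\beta+2r^{-1/5})/\nu.$$
Since $S/t=2\mu/(\nu R)$ at every radius, the event in that proposition implies
$$\lambda_{B_{2\rho}}\le\frac{\lambda_*}{\rho^2}\Big(1+\frac{2(\beta+\rho^{-1/5})}{\nu\rho}\Big)\le\frac{\lambda_*}{r^2}$$
for large $r$. Moreover, $\nu|B_\rho|=\nu|B_r|+\beta|\partial B_r|+O(r^{d-1-1/5})$. Therefore
$$\operatorname{Prob}\big(\lambda_{B_{3r}}\le\lambda_*r^{-2}\big)\ge\exp\{-\Psi(r)-Cr^{d-1-\delta}\},\tag{4.8}$$
and (4.4) completes the proof. ∎

*Proof of Theorem 2.4.* Let $r_\pm:=\varrho_t-\sigma/\nu\pm\varrho_t^{-\delta/2}$. Then
$$\Psi(r_\pm)=d\ln t\pm(\nu d\omega_d+o(1))\,\varrho_t^{d-1-\delta/2},\qquad\varrho_t^{d-1-\delta/2}\gg(\ln t)^{1/3}.$$
By (4.4) and (2.2),
$$\operatorname{Prob}(\lambda_{\Lambda_t}\le\lambda_*r_+^{-2})\le\exp\{-(\ln t)^{1/3}\}.$$

Put $t':=t(\ln t)^{-5}$. The box $\Lambda_{t'}$ contains at least $c(t'/\varrho_t)^d$ balls of radius $3r_-$ with disjoint $a$-neighbourhoods. By (4.8) and independence, one of them has eigenvalue at most $\lambda_*r_-^{-2}$, except with probability at most $\exp\{-(\ln t)^{1/3}\}$.

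Both bounds are summable along $t=2^j$. Since $\varrho_{2t}-\varrho_t=O(1/\varrho_t)$, the Borel–Cantelli lemma and monotonicity in the domain give (2.3). They also give (2.3) with $\lambda_{\Lambda_{t'}}$ on the left.

For soft obstacles, the upper bound on $U(t)$ follows from (4.5). Almost surely, $V\le C\ln t$ on $\Lambda_t$ for large $t$. Keeping only paths that stay in $\Lambda_t$, we get $u(x,t')\ge e^{-Ct'\ln t}$ for $x\in\Lambda_{t'}$. By the Markov property and (4.6),
$$U(t)\ge c\exp\{-Ct'\ln t-t\lambda_{\Lambda_{t'}}\}.$$
This suffices, because $t'\ln t=o(t\varrho_t^{-4})$. ∎

### 4.5 Proof of the properties of the surface tension

*Proof of Theorem 2.5.* Part 1 follows from Propositions 4.1 and 4.2 and from (4.2), on letting $R\to\infty$.

For part 2, condition on $B_{R-a}$ containing no point of $\Pi$. This has probability $\exp\{-\nu|B_R|+(\nu a+o(1))S\}$. By (4.1), the conditional mean of $\int V\varphi_R^2$ is at most
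$$\nu\|W\|_1\int_{|x|>R-2a}\varphi_R^2=\big(\tfrac83\nu^2a^3\|W\|_1+o(1)\big)S.$$
Use $\varphi_R$ as a test function and apply Jensen's inequality. This gives $\sigma\le-\nu a+\frac83\nu^2a^3\|W\|_1$.

For part 3, fix $a'<a$ and $\eta\in(0,1)$, and let $\mathcal G:=\{|\mathcal S_t^{a'}|\ge|B_{(1-\eta)R}|\}$. On $\mathcal G$, the Brunn–Minkowski inequality gives
$$|\mathcal S_t^a|\ge|\mathcal S_t^{a'}|+(a-a')(1-\eta)^{d-1}S.$$
For $\varepsilon>0$, the complement of $\mathcal G$ contributes to (1.3) at most
$$e^{\varepsilon|B_{(1-\eta)R}|}\,\mathbb E_0e^{-(\nu+\varepsilon)|\mathcal S_t^{a'}|}.$$
Replacing $\nu$ by $\nu+\varepsilon$ increases $\Phi(t)$ by $\varepsilon|B_R|+O(\varepsilon^2R^d)$. For small $\varepsilon$, the last display is therefore at most $e^{-\Phi(t)-c_\eta R^d}$ with $c_\eta>0$, which is negligible. Now compare (2.1) for $a$ and $a'$, and let $\eta\downarrow0$. ∎

## 5. Preparations

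### 5.1 A circumscribed polytope

Choose a maximal $R^{1/4}$-separated set $\{y_i\}\subset\partial B_R$, and put
$$P:=\bigcap_i\{x:x\cdot y_i\le R^2\}.$$
The face $F_i$ of $P$ is the intersection of the tangent plane at $y_i$ with the Voronoi cone of $y_i$. It is convex, contains the disc of radius $R^{1/4}/3$ about $y_i$, and lies within distance $2R^{1/4}$ of $y_i$. Consequently $B_R\subset P\subset \overline B_{R+2R^{-1/2}}$, and
$$|P|\le|B_R|+CSR^{-1/2},\qquad|\partial P|=S(1+O(1/R)).\tag{5.1}$$
For any grid of side $L$ in the plane of $F_i$, the grid cubes contained in $F_i$ cover all but a fraction $O(LR^{-1/4})$ of it.

### 5.2 Two inequalities

We use the quantitative Faber–Krahn inequality [BDV15]. If $G$ is open, $|G|=|B_\rho|$ and $f\in H_0^1(G)$, then
$$\int|\nabla f|^2\ge\frac{\lambda_*}{\rho^2}\bigg(1+c\,\inf_x\frac{|G\triangle B_\rho(x)|^2}{|G|^2}\bigg)\int f^2.\tag{5.2}$$

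**Lemma 5.1.** *Let $m$ be large, and let $Q$ be a cube with side in $[m,5m]$. Let $f\in H^1(Q)$. If $Q$ contains a point of $\Pi$, or a unit cube on which $f=0$, then*
$$\int_Qf^2\le Cm^d(\ln m)^2\,\mathcal H_Q(f).$$

*Proof.* Write $f_{Q'}$ for the mean of $f$ over $Q'$. There is a cube $Q_0\subset Q$ of fixed side on which $V\ge c$ or $f=0$, so $f_{Q_0}^2\le C\mathcal H_Q(f)$. Join $Q_0$ to $Q$ by $O(\ln m)$ nested cubes $Q_j$, with sides at most doubling at each step. Since $d\ge2$, Poincaré's inequality gives
$$|f_{Q_j}-f_{Q_{j+1}}|\le C\|\nabla f\|_{L^2(Q)}.$$
Hence $f_Q^2\le C(\ln m)^2\mathcal H_Q(f)$. Finally, $\int_Q(f-f_Q)^2\le Cm^2\int_Q|\nabla f|^2$. ∎

### 5.3 Entropy of eigenfunctions

Let $\mathcal V$ be a union of cubes of a grid of side $m$, where $m$ is large and $|\mathcal V|\le CR^d$. Let $b=b(\mathcal V)$ be the number of grid faces in $\partial\mathcal V$, and put
$$\mathcal V_m:=\{x:\operatorname{dist}(x,\mathcal V^c)\ge m\}.$$

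**Lemma 5.2.** *Consider all functions $\psi$ with $\|\psi\|_2^2\le t$ that solve $-\Delta\psi=\lambda\psi$ on $\{\operatorname{dist}(\cdot,\mathcal V^c)>a\}$ for some $\lambda\in[0,CR^{-2}]$. They can be divided into at most $\exp\{Cb(\ln R)^{d+2}\}$ classes such that any two members $\psi,w$ of one class satisfy*
$$|\psi-w|+|\nabla\psi-\nabla w|\le1/R\quad\text{on }\mathcal V_m.\tag{5.3}$$

*Proof.* Let $M_0$ be a large constant and $r_x:=\operatorname{dist}(x,\mathcal V^c)/M_0\le CR$. By Vitali's lemma, $\mathcal V_m$ is covered by balls $B_{r_x}(x)$, $x\in\mathcal V_m$, whose concentric fifths are disjoint. Each centre is within $Cr_x$ of the midpoint of a face of $\partial\mathcal V$. So each dyadic range of radii contains at most $Cb$ of these balls, and there are at most $Cb\ln R$ in total.

The function $\psi(x')e^{\sqrt\lambda s}$ is harmonic in the $(d+1)$-dimensional ball of radius $M_0r_x/2$ about $(x,0)$. Its $L^2$-norm there is at most $R^C$. By the derivative estimates for harmonic functions, the Taylor coefficients of $\psi$ in the variable $(x'-x)/r_x$ are bounded by $R^C(4d)^{-j}$ in degree $j$, provided $M_0$ is large.

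It is therefore enough to record the coefficients of degree at most $C\ln R$, each to precision $R^{-C}$. This leaves $\exp\{C(\ln R)^{d+1}\}$ possibilities for each ball. ∎

## 6. Gluing

*Proof of Proposition 4.1.* Fix a tile of size $J\le R^{1/100}$.

*Step 1: The event.* On each face of $P$ take a grid of side $L$, and keep the cubes contained in the face. On each of them erect a copy of the tile, outside $P$ and with its top face on the cube. The copy at grid position $k\in\mathbb Z^{d-1}$ is reflected in each coordinate $j$ for which $k_j$ is odd. Thus adjacent copies are mirror images in their common wall. The copies are disjoint because $P$ is convex, and their number $M$ satisfies
$$ML^{d-1}=S\big(1+O(JR^{-1/4})\big).$$

Require that $\Pi$ has no point in $P$ or in any copy of $A$, and that every copy has an admissible function satisfying (4.3). Since $W$ is radial, this event has probability $e^{-\nu|P|}(e^{-\nu|A|}p)^M$. By (5.1), this is at least
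$$\exp\{-\nu|B_R|-(\alpha+R^{-1/5})S\}.$$

*Step 2: A test function.* Let $\Sigma$ be the union of $P$ and the closed copies. On the event of Step 1, define $f_0$ to be $\kappa+\varphi_R$ on $P$ and the chosen admissible function on each copy. The traces agree on all common faces. Put
$$f:=\zeta f_0,\qquad\zeta(x):=\min\{1,(\operatorname{dist}(x,\Sigma^c)-a)_+\}.$$
Then $f\in H^1_0(B_{2R})$.

We claim that, up to a null set, an obstacle meets $\{f\ne0\}$ only in the copy that contains its centre. Let $y\in\Pi$, $|x-y|<a$ and $f(x)\ne0$. The segment from $y$ to $x$ lies in $\Sigma$, because $\zeta(x)>0$. So $y$ lies in a copy of $\mathcal C\setminus A$, at distance at least $a$ from $P$. The segment therefore avoids $P$ and stays over one face.

Suppose that $x$ and $y$ lie in different copies. Fold the copies over that face onto the one containing $x$. Folding does not increase distances and maps copies of $\mathcal C\setminus A$ onto each other. So $x$ is within distance $a$ of both $\partial\mathcal C$ and $\mathcal C\setminus A$ in its own copy. Admissibility gives $f_0(x)=0$, a contradiction. This proves the claim.

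*Step 3: The Rayleigh quotient.* Admissible functions vanish near the bottom face. Hence $\zeta$ changes $f_0$ only in two regions.

- It changes $f_0$ in at most $CJSR^{-1/4}$ copies near the rims of the faces. In each of them $\int f_0^2\le h^2\mathcal E$, by Poincaré's inequality from the bottom face.
- It changes $f_0$ in a part of $P$ of volume at most $CJSR^{-1/4}$. There $f_0\le\kappa+C$ and $|\nabla f_0|\le C$.

Together with (4.1), this yields
$$\mathcal H(f)\le\mu t+M\mathcal E+CJ^4SR^{-1/4},\qquad\int f^2\ge t+\frac{2q\kappa S}{\mu}-CJ^2S.$$
Since $S/(\mu t)=O(1/R)$, we conclude that
$$t\lambda_{B_{2R}}\le\mu t+M\mathcal E-2q\kappa S+CJ^4SR^{-1/4}\le\mu t+(\beta+R^{-1/5})S.$$
The bound on $\sigma_R$ follows because $B_{2R}\subset\Lambda_t$. ∎

## 7. The vacant set and the boundary layer

We now begin the proof of Proposition 4.2. Fix the scales
$$\epsilon:=\frac1{10^5d},\qquad n:=R^\epsilon,\qquad k_1:=n^5,\qquad L:=\lceil n^{20}\rceil,\qquad K:=L^{2d+6}.\tag{7.1}$$
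Then $K\le R^{1/600}$ for large $R$. Choose $m$ with $m^d\in[n^3,2n^3]$ and $t/m\in\mathbb N$. The symbol $\mathfrak e$ denotes a deterministic quantity of order $R^{d-1}n^{-1/2}$, which may change from line to line.

Write $\lambda:=\lambda_{\Lambda_t}$. When $\lambda<\infty$, let $\psi\ge0$ be a corresponding eigenfunction, extended by zero and normalized so that
$$\|\psi\|_2^2=t,\qquad\mathcal H(\psi)=t\lambda.$$
It is continuous. For hard obstacles this holds because the free region satisfies an exterior cone condition.

Divide space by the grid $m\mathbb Z^d$. Call a cube *vacant* if it lies in $\overline\Lambda_t$ and contains no point of $\Pi$. Let $\mathcal V$ be the union of the vacant cubes, and let $b=b(\mathcal V)$. For a non-vacant cube $Q$, let $\widehat Q$ be the concentric cube of side $5m$. Lemma 5.1 applies on both $Q$ and $\widehat Q$ to any function that vanishes outside $\Lambda_t$.

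### 7.1 A priori bounds

For a level $k\in[n^2,K]$, set
$$u_k:=(\psi-k)_+,\qquad v_k:=\psi\wedge k,\qquad\tau_k:=\int u_k^2,$$
$$\Gamma_k:=\mathcal H(v_k)+\nu\big|\mathcal V\cap\{\psi\le k\}\big|,\qquad D_k:=\int|\nabla u_k|^2+\nu|\{\psi>k\}|-\Phi(\tau_k).$$
Here $\Gamma_k$ is the cost of the layer below level $k$. By (5.2), the deficit $D_k$ is non-negative. Since $t\lambda\ge\int|\nabla u_k|^2+\mathcal H(v_k)$, we have
$$t\lambda+\nu|\mathcal V|\ge\Phi(\tau_k)+D_k+\Gamma_k-\nu\big|\{\psi>k\}\setminus\mathcal V\big|.\tag{7.2}$$

**Lemma 7.1.** *For large $R$ we have $|\sigma_R|\le Cn^2$. There is an event $\Omega$ with $\langle e^{-t\lambda};\Omega\rangle\ge Z(t)/2$ on which*
$$t\lambda+\nu|\mathcal V|\le\Phi(t)+CR^{d-1},\qquad b\le CR^{d-1}/n,\tag{7.3}$$
$$\Gamma_k+D_k\le CkR^{d-1}\quad\text{for all }k\in[n^2,K],\qquad\big|\{\psi>k_1\}\setminus\mathcal V\big|\le R^{d-1}/n.\tag{7.4}$$

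*Proof.* Let $\Omega_0:=\{t\lambda\le C_0R^d,\ |\mathcal V|\le C_0R^d\}$. The probability that at least $j$ cubes are vacant is at most $(2t)^{dj}e^{-\nu m^dj}$, and $m^d\gg\ln t$. By (4.2), $\Omega_0^c$ contributes at most $Z(t)/4$ to $Z(t)$ if $C_0$ is large.

We first derive deterministic bounds on $\Omega_0$. Lemma 5.1 gives
$$k^2\big|\{\psi>k\}\setminus\mathcal V\big|\le\int_{\mathcal V^c}v_k^2\le Cn^3(\ln n)^2\,\mathcal H(v_k).\tag{7.5}$$
As $\mathcal H(v_k)\le t\lambda$ and $k\ge n^2$, this implies $|\{\psi>k\}|\le CR^d$ and $\int v_k^2\le Ck^2R^d$. Hence $\int u_k\le CR^{d+1}$, and
$$t-\tau_k=2k\int u_k+\int v_k^2=2k\int u_k+O(k^2R^d)\le CkR^{d+1}.\tag{7.6}$$
In particular, $\Phi(\tau_k)\ge\Phi(t)-CkR^{d-1}$.

Next consider a vacant cube $Q'$ that shares a face with a non-vacant cube $Q$. There are two possibilities.

- We have $\psi\le k$ on at least half of $Q'$. Then $Q'$ contributes at least $\nu m^d/2$ to $\Gamma_k$.
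- We have $\int_{\widehat Q}v_k^2\ge k^2m^d/2$. Then $\mathcal H_{\widehat Q}(v_k)\ge ck^2(\ln n)^{-2}\ge m^d$, by Lemma 5.1.

The cubes $\widehat Q$ have bounded overlap, so
$$b\le C\,\Gamma_k/n^3.\tag{7.7}$$
Put $\Xi:=t\lambda+\nu|\mathcal V|-(d+1)b\ln t$. Combining (7.2) and (7.5)–(7.7), we obtain
$$\Xi\ge\Phi(t)-CkR^{d-1}+D_k+\tfrac12\Gamma_k\quad\text{on }\Omega_0.\tag{7.8}$$

A bounded union of grid cubes is determined by its boundary faces. So there are at most $(Ct^d)^b$ possible sets $\mathcal V$ with $b$ faces, and each occurs with probability at most $e^{-\nu|\mathcal V|}$. Therefore
$$\big\langle e^{\nu|\mathcal V|-(d+1)b\ln t}\big\rangle\le2,\qquad\text{and hence}\qquad\langle e^{-t\lambda};\Xi\ge y\rangle\le2e^{-y}\quad\text{for all }y.$$
With (7.8) at $k=n^2$, this gives $\sigma_R\ge-Cn^2$. With (4.2), it shows that
$$\Omega:=\Omega_0\cap\{\Xi\le\Phi(t)+C_1R^{d-1}\}$$
carries at least half of $Z(t)$ when $C_1$ is large.

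On $\Omega$, (7.8) gives the first bound in (7.4). Then (7.7) at $k=n^2$ bounds $b$, which gives (7.3). Finally, (7.5) at $k=k_1$ gives the second bound in (7.4). ∎

### 7.2 The part above level $K$

**Lemma 7.2.** *On $\Omega$ there is $x_0\in\mathbb Z^d\cap\Lambda_{2t}$ such that*
$$\big|\{\psi>K\}\triangle B_R(x_0)\big|\le R^{d-1/3}.\tag{7.9}$$
*Moreover, on $\Omega$,*
$$t\lambda+\nu|\mathcal V|\ge\Phi(t)+\Gamma_K-2qKS-\mathfrak e.\tag{7.10}$$

*Proof.* Let $\eta:=\sqrt{K/R}$, and define $\rho$ by $|B_\rho|=|\{\psi>K\}|$. By (7.6), $\tau_K=t(1+O(\eta^2))$. Write
$$D_K=\Big[\int|\nabla u_K|^2-\frac{\lambda_*\tau_K}{\rho^2}\Big]+\Big[\frac{\lambda_*\tau_K}{\rho^2}+\nu|B_\rho|-\Phi(\tau_K)\Big].$$
Both brackets are non-negative, so by (7.4) each is at most $C\eta^2R^d$.

The minimum in (1.4) is non-degenerate, so the second bracket gives $\rho=R(1+O(\eta))$. The first bracket and (5.2) then show that $\{\psi>K\}$ differs from a ball of radius $R$ by volume $O(\eta R^d)$. Rounding its centre gives (7.9).

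Let $u^*\in H^1_0(B_\rho)$ be the symmetric decreasing rearrangement of $u_K$. By the Pólya–Szegő inequality, its Rayleigh quotient is at most $\lambda_*\rho^{-2}(1+C\eta^2)$. By the spectral gap of the ball, $u^*$ is within $C\eta\sqrt t$ in $L^2$ of the non-negative ground state of $B_\rho$ with norm $\sqrt t$. Thus, by (4.1),
$$\int u_K=\int u^*=(1+O(\eta))\,\frac{qS}{\mu}.$$
Insert this in (7.6) and use $\Phi'(t)=\mu$ to get
$$\Phi(\tau_K)=\Phi(t)-2qKS+O(K\eta R^{d-1}).$$
Now (7.10) follows from (7.2) and (7.4). ∎

### 7.3 The part below level $K$

Work on $\Omega$, and put
$$v:=\psi\wedge K,\qquad\tilde v:=v\vee k_1,\qquad Y(x):=-\frac{x-x_0}{|x-x_0|}.$$
The density of $\Gamma_K$ is
$$\gamma:=|\nabla v|^2+Vv^2+\nu\,\mathbf 1_{\mathcal V\cap\{\psi\le K\}}.$$
Following (3.1), define the *excess*
$$\Theta:=\gamma-2q\,Y\cdot\nabla\tilde v+2\nu\,\mathbf 1_{\{\psi>k_1\}\setminus\mathcal V}.$$
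Almost everywhere,
$$\Theta\ge\tfrac12\big|\nabla v-qY\,\mathbf 1_{\mathcal V\cap\{k_1<\psi<K\}}\big|^2+Vv^2\ge0.\tag{7.11}$$
On $\mathcal V\cap\{k_1<\psi<K\}$ this is (3.1). On $\{k_1<\psi<K\}\setminus\mathcal V$ it follows from $2q|\nabla v|\le\frac12|\nabla v|^2+2\nu$. Elsewhere $\nabla\tilde v=0$.

Define the sets
$$\mathcal W:=\{\operatorname{dist}(\cdot,\mathcal V^c)\le2m\},\qquad\mathcal U:=\{\operatorname{dist}(\cdot,\partial\mathcal V)\le4m\},$$
and the measure
$$\mathfrak m(dx):=\big[\Theta+\mathbf 1_{\mathcal W}\,(v^2+|\nabla v|^2)+\mathbf 1_{\mathcal U}\big]\,dx.$$

**Lemma 7.3.** *On $\Omega$,*
$$\int\Theta\le\Gamma_K-2q(K-k_1)S+\mathfrak e,\qquad\mathfrak m(\mathbb R^d)\le n^9R^{d-1}.\tag{7.12}$$

*Proof.* Integrate by parts, and use (7.9) and $(d-1)\int_{B_R}|x|^{-1}dx=S$:
$$\int Y\cdot\nabla\tilde v=(d-1)\int\frac{\tilde v-k_1}{|x-x_0|}\,dx\ge(K-k_1)\big(S-CR^{d-1-1/6}\big).$$
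Here we used that $|x-x_0|^{-1}$ has integral at most $C|G|^{(d-1)/d}$ over any set $G$. Together with (7.4), this proves the first claim.

By (7.3) and (7.10), $\Gamma_K\le2qKS+CR^{d-1}$. Hence $\int\Theta\le Cn^5R^{d-1}$.

Let $\widehat{\mathcal W}\supset\mathcal W$ be the union of the cubes $\widehat Q$ over non-vacant $Q$. Both $\mathcal U$ and $\mathcal V\cap\widehat{\mathcal W}$ have volume at most $Cbm^d\le Cn^2R^{d-1}$. By (7.11),
$$\mathcal H_{\widehat{\mathcal W}}(v)\le4\int\Theta+2\nu\big|\mathcal V\cap\widehat{\mathcal W}\big|\le Cn^5R^{d-1}.$$
Lemma 5.1 now gives $\int_{\mathcal W}v^2\le Cn^8(\ln n)^2R^{d-1}$. This proves the second claim. ∎

## 8. Extraction of a tile

For each possible $\mathcal V$, fix a representative of every class in Lemma 5.2. On $\Omega$, let $w$ be the representative of the class of $\psi$.

### 8.1 Tubes

Translate the polytope $P$ to $x_0$, and put $H:=R^{5/6}$. Shrink each face about its point of tangency by the factor $1-H/R$. The normal prisms reaching a distance $H$ to either side of the shrunken faces lie in distinct Voronoi cones, so they are disjoint.

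In each prism use orthonormal coordinates $(y,s)$, where $s$ is the signed distance from the plane of the face, positive towards $x_0$. The inward normal $e=\nabla s$ satisfies
$$|Y-e|\le R^{-1/2}\quad\text{in the prism}.\tag{8.1}$$

Put a grid of side $L$ on each face, and translate all these grids by a common $z\in\{0,\dots,L-1\}^{d-1}$. A *tube* is a set $T=Q\times(-H,H)$, where $Q$ is a grid cube contained in a shrunken face. The bases of the tubes have total area $S(1+O(R^{-1/6}))$.

Averaging over $z$ and using (7.12), we can choose $z$ so that
$$\sum_T\mathfrak m\big(\{(y,s)\in T:\operatorname{dist}(y,\partial Q)\le a+1\}\big)\le Cn^9R^{d-1}/L.\tag{8.2}$$

Call a tube *good* if
$$\mathfrak m(T)\le L^d,\qquad\int_T\gamma\le K^2L^{d-1},\qquad\big|T\cap\big(\{\psi>K\}\triangle B_R(x_0)\big)\big|\le\tfrac1{10}HL^{d-1}.\tag{8.3}$$
By (7.12), (7.4) and (7.9), these conditions fail for fractions $O(n^{-11})$, $O(1/K)$ and $O(R^{-1/6})$ of the tubes, respectively. So the number $M$ of good tubes satisfies
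$$ML^{d-1}=S\big(1+O(n^{-10})\big).\tag{8.4}$$

### 8.2 Locating the layer in a good tube

Let $\bar v(s)$ be the mean of $v$ over the section $Q\times\{s\}$. The next lemma finds a short stretch of the tube in which $\psi$ rises from almost zero to an almost constant value.

**Lemma 8.1.** *For each good tube there are $s_0\in(a+2)\mathbb Z$ and $s_2\in\mathbb Z$ in $(-H,H)$, with $a+2+\sqrt K\le s_2-s_0\le CK^2$, such that the following hold for $T_0:=Q\times(s_0,s_2)$.*

1. *The slab $Q\times(s_0,s_0+a+2)$ is disjoint from $\mathcal V$ and has $\mathfrak m$-measure at most $1$.*
2. *We have $\psi<K$ on $\overline T_0\cap\mathcal V_m$, and $|T_0\cap\{\psi>K\}|\le1$.*
3. *We have $K/4\le\bar v\le K/2$ on $I:=[s_2-\sqrt K,s_2]$.*
4. *For some $s_1\in I$, the section $Q\times\{s_1\}$ is at distance at least $3m$ from $\mathcal V^c$, and $\int_Q|\nabla_yw(y,s_1)|^2dy\le L^{-2}$.*

*Proof.* Cut $T$ into slabs at the heights $(a+2)\mathbb Z$. Call a slab *regular* if its $\mathfrak m$-measure is at most $1$ and its distance from $\partial\mathcal V$ exceeds $3m$. A slab within distance $3m$ of $\partial\mathcal V$ meets $\mathcal U$ in volume at least $c$. By (8.3), all but $CL^d$ slabs are therefore regular.

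A regular slab is either *inner* (contained in $\mathcal V$) or *outer* (disjoint from $\mathcal V$). On an outer slab $\int(v^2+|\nabla v|^2)\le1$, so $\bar v\le C$ there.

*Choice of $s_0$ and $s_2$.* The half-tube $\{s<0\}$ lies outside $B_R(x_0)$. By (8.3), $\mathcal V$ occupies at most a fifth of it, so it contains an outer slab. The part $\{s>1\}$ lies inside $B_R(x_0)$. By (8.3), it contains a section with $\bar v>K/2$.

Let $s^*$ be the first height above that outer slab at which $\bar v=K/2$. Let $s_0$ be the bottom of the last outer slab below $s^*$, and let $s_2:=\lfloor s^*\rfloor$. Then part 1 holds, and $\bar v\le K/2$ on $[s_0,s^*]$.

In each inner slab between $s_0$ and $s^*$, the set $\{\psi\le K\}$ fills at least half of the volume. The bound on $\int_T\gamma$ shows that there are at most $CK^2$ such slabs. Hence $s^*-s_0\le CK^2$.

*Part 3.* By (7.11), $|\nabla v|\le q+\sqrt{2\Theta}$. So for $s\in[s_0,s^*]$ with $s^*-s\le2\sqrt K$, the Cauchy–Schwarz inequality gives
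$$K/2-\bar v(s)\le2q\sqrt K+2(L\sqrt K)^{1/2}\le K/4.$$
These heights therefore miss all outer slabs. This proves part 3 and the lower bound on $s_2-s_0$.

*Part 2.* By (7.11) and (8.1), $|\nabla_yv|^2\le4\Theta+2\nu/R$. Using Poincaré's inequality on each section, we obtain
$$\int_{T_0}|\nabla_yv|^2\le CL^d,\qquad\int_{T_0}(v-\bar v)^2\le CL^{d+2}.\tag{8.5}$$
Suppose that $\psi(x)\ge K$ at some $x\in\overline T_0\cap\mathcal V_m$. The function $\psi(x')e^{\sqrt\lambda r}$ is non-negative and harmonic in the $(d+1)$-dimensional ball of radius $m-a$ about $(x,0)$. Harnack's inequality gives $\psi\ge(1-C/m)K$ on $B_1(x)$. Since $\bar v\le K/2$, it follows that $\int_{T_0}(v-\bar v)^2\ge cK^2$. This contradicts (8.5).

Consequently $T_0\cap\{\psi>K\}\subset\mathcal W$, and the volume of this set is at most $\mathfrak m(T)/K^2\le1$.

*Part 4.* No outer slab meets $Q\times I$, and $|I|=L^{d+3}$. So inner slabs cover at least half of $I$. By (8.5), one of their sections at a height in $I$ has $\int_Q|\nabla_yv|^2\le CL^{-3}$. On this section $v=\psi$ by part 2, and (5.3) gives the bound for $w$. ∎

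From now on, $s_1$ is the smallest height with the property in part 4. It is determined by $\mathcal V$, $w$, $T$ and $s_2$.

### 8.3 The tile of a good tube

Let $\bar w$ be the mean of $w$ over $Q\times\{s_1\}$. By Lemma 8.1 and (5.3), $\bar w\in[K/5,K/2+1]$ and
$$\int_Q\big(w(y,s_1)-\bar w\big)^2dy\le C.\tag{8.6}$$
Put $\mathcal C_0:=Q\times(s_0,s_1)$. We add an obstacle-free slab of unit thickness on top of $\mathcal C_0$, and define
$$\mathcal C:=Q\times(s_0,s_1+1),\qquad A:=\mathcal C\setminus(\mathcal C_0\setminus\mathcal V),\qquad\kappa:=\bar w+q.$$
Introduce the cutoff functions
$$\theta(x):=\min\Big\{1,\Big(\frac{\operatorname{dist}(x,\mathcal V^c)}m-1\Big)_+\Big\},$$
$$\chi(y,s):=\min\big\{1,\ (\operatorname{dist}(y,\partial Q)-a)_+,\ (s-s_0-a-1)_+\big\}.$$
Define $f\in H^1(\mathcal C)$ by
$$f:=\theta w+(1-\theta)\chi v\ \text{ on }\mathcal C_0,\qquad f(y,s_1+r):=(1-r)\,w(y,s_1)+r\kappa\ \text{ for }r\in[0,1].$$
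The two definitions agree at height $s_1$, where $\theta=1$.

The trace $g$ of $f$ is zero on the bottom, $\kappa$ on the top, and $\theta w$ on the walls of $\mathcal C_0$. On the walls of the added slab it is given by the second formula. So **$g$ depends only on $\mathcal V$, $w$, $T$, $s_0$ and $s_2$.**

The function $f$ is admissible. Near the bottom, $\theta=\chi=0$. Points within distance $a$ of $\mathcal C\setminus A$ lie in $\mathcal C_0$, are far from the top, and have $\theta=0$. If they are also within distance $a$ of $\partial\mathcal C$, then $\chi=0$.

Let $\mathcal E$ be the left side of (4.3) for this $f$, rounded up to an integer. Up to an isometry, $(\mathcal C,A,g,\mathcal E)$ are the data of a tile.

**Lemma 8.2.** *On $\Omega$, the data associated with the good tubes satisfy $\mathcal E_i\le K^3$ and*
$$\sum_{i=1}^M\big(\mathcal E_i+\nu|A_i|-2q\kappa_iL^{d-1}\big)\le t\lambda+\nu|\mathcal V|-\Phi(t)+\mathfrak e.\tag{8.7}$$

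*Proof.* Fix a good tube. By Lemma 8.1(2), $v=\psi$ wherever $\theta>0$ in $\mathcal C_0$. Hence, on $\mathcal C_0$,
$$f=\big[1-(1-\theta)(1-\chi)\big]v+\theta(w-\psi).$$
The first term lies between $0$ and $v$. It differs from $v$ only on $\mathcal W\cap\{\chi<1\}$, where its squared gradient is at most $C(v^2+|\nabla v|^2)$. The second term is supported where $V=0$. By (5.3), it changes the energy by at most $CK^4/R\le1$.

On the added slab, $\partial_sf=q+(\bar w-w)$, and $\bar w-w$ has mean zero. By (8.6) and Lemma 8.1(4), the energy there is at most $\nu L^{d-1}+C$. Since $V'\le V$, we obtain
$$\mathcal E\le\mathcal H_{\mathcal C_0}(v)+\nu L^{d-1}+C\,\mathfrak m\big(\mathcal C_0\cap\{\chi<1\}\big)+C.\tag{8.8}$$
By (8.3), this is at most $K^3$. By Lemma 8.1(2), we also have
$$|A|\le\big|\mathcal C_0\cap\mathcal V\cap\{\psi\le K\}\big|+L^{d-1}+1.\tag{8.9}$$

Next we bound the flux through $\mathcal C_0$. By (8.1), replacing $Y$ by $e$ changes $\int_{\mathcal C_0}Y\cdot\nabla\tilde v$ by at most $K^4R^{-1/2}\le1$. On the bottom face, $\tilde v\ge k_1$. On the top face, $\tilde v\le w+|w-\bar w|+1/R$, because $\bar w\ge k_1$. With (8.6), this gives
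$$\int_{\mathcal C_0}Y\cdot\nabla\tilde v\le(\bar w-k_1)L^{d-1}+CL^{(d-1)/2}.\tag{8.10}$$

Combine (8.8)–(8.10), and use $2q\kappa=2q\bar w+2\nu$. The result is
$$\mathcal E+\nu|A|-2q\kappa L^{d-1}\le\int_{\mathcal C_0}\Theta-2qk_1L^{d-1}+C\,\mathfrak m\big(\mathcal C_0\cap\{\chi<1\}\big)+CL^{(d-1)/2}.$$
Now sum over the good tubes. The last two terms contribute at most $\mathfrak e$, by (8.2) and Lemma 8.1(1). Since $\Theta\ge0$, (8.4) and (7.12) bound the total by
$$\int\Theta-2qk_1S+\mathfrak e\le\Gamma_K-2qKS+\mathfrak e.$$
An application of (7.10) proves (8.7). ∎

### 8.4 Counting

*Proof of Proposition 4.2.* Assign to each configuration in $\Omega$ a *label* that records:

- the set $\mathcal V$ and the representative $w$;
- the centre $x_0$, the shift $z$ and the list of good tubes;
- the numbers $s_0$, $s_2$ and $\mathcal E$ for each good tube.

By (7.3) and Lemma 5.2, the logarithm of the number of labels is at most
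$$C\,\frac{R^{d-1}}n(\ln R)^{d+2}+C\,\frac{R^{d-1}}{L^{d-1}}\ln R\le\mathfrak e.$$
A label determines the data of all the tiles, and hence their probabilities $p_i$.

Fix a label. Every configuration with this label has no point in $\mathcal V$. In each tile it also has an admissible function satisfying (4.3). These requirements concern $\Pi$ in the disjoint deterministic sets $\mathcal V$ and $\mathcal C_i\setminus A_i$. They are therefore independent, and together they have probability
$$e^{-\nu|\mathcal V|}\prod_{i=1}^Mp_i.$$
Labels with some $p_i=0$ can be discarded. By (8.7), the contribution of any other label to $\langle e^{-t\lambda};\Omega\rangle$ is at most
$$\exp\Big\{-\Phi(t)-L^{d-1}\sum_{i=1}^M(\alpha_i+\beta_i)+\mathfrak e\Big\}.$$

Since $\langle e^{-t\lambda};\Omega\rangle\ge\frac12e^{-\Phi(t)-\sigma_RS}$, there is a label for which
$$L^{d-1}\sum_{i=1}^M(\alpha_i+\beta_i)\le\sigma_RS+\mathfrak e.$$
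By (8.4) and $|\sigma_R|\le Cn^2$, the cheapest tile of this label has cost at most $\sigma_R+Cn^{-1/2}$.

For that tile, $-\ln p\le L^{d-1}(\alpha+\beta+2q\kappa)\le K^2$. Also, $L$, $h$, $\kappa$ and $\mathcal E$ are all at most $K^3$. Its size is therefore at most $K^3\le R^{1/200}$. The proposition follows with $\delta:=\epsilon/3$. ∎
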